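\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ppr}{{\mathcal{P}^{\operatorname{pr}}}}
\newcommand{\Pth}{{\mathcal{P}^{\operatorname{th}}}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Sift}{\mathcal{S}}
\newcommand{\dens}{\mathfrak{d}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title[Prime components in short intervals]{Curvatures of prime components of Apollonian circle packings in short intervals}
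\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Friedlander et al.\ showed that a thickened prime component of an Apollonian circle packing has $\gg X/(\log\log X)^{1/2}$ distinct curvatures up to $X$. We prove an asymptotic local-to-global theorem in \emph{every} interval $(X,X+Y]$ with $X^{2/3+\eps}\le Y\le X$. Apart from a proportion $O((\log X)^{-1/4})$, each admissible integer of the interval occurs in the thickened component, and does so at least $(\log X)^{1/4}$ times. The same holds for the admissible primes in the prime component, and there is a version for sifted sets of any dimension. We deduce the growth conjecture of Friedlander et al., and bounds for small and large gaps in a prime component.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Take four mutually tangent circles, inscribe a circle in each triangular gap, and repeat forever. The result is an Apollonian circle packing $\PP$. We always assume that $\PP$ is primitive and integral, so that its curvatures are integers with no common factor. An integer is \emph{admissible} if it is congruent modulo $24$ to a curvature of $\PP$. There are $r_\PP\in\{6,8\}$ admissible classes, of which $s_\PP\in\{1,2\}$ are invertible.

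Following a question of Sarnak, Friedlander, Fuchs, Harris, Hsu, Rickards, Sanden, Schindler and Stange \cite{FFH} study two kinds of subset of $\PP$.
\begin{itemize}
\item A \emph{prime component} $\Ppr$ is a connected component of the tangency graph on the circles of odd prime curvature.
\item Its \emph{thickening} $\Pth$ consists of $\Ppr$ and all circles that touch it.
\end{itemize}
For a set $\mathcal X$ of circles, let $N_{\mathcal X}(X)$ be the number of distinct positive curvatures up to $X$ in $\mathcal X$, and let $C_{\mathcal X}(X)$ count them with multiplicity. The guiding problem is the following.

\begin{conjecture}[\cite{FFH}]\label{conj}
With finitely many exceptions, every curvature of $\PP$ occurs in $\Pth$, and every prime curvature of $\PP$ occurs in $\Ppr$.
\end{conjecture}

The main theorem of \cite{FFH} is the bound
\begin{equation}\label{eq:old}
N_\Pth(X)\gg \frac{X}{(\log\log X)^{1/2}}.
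\end{equation}
We replace it by an asymptotic formula, with an explicit saving, that holds in short intervals.

\begin{theorem}\label{thm:main}
Let $\Ppr$ be any prime component and let $0<\eps\le 1/3$. For all large $X$ and all $Y$ with $X^{2/3+\eps}\le Y\le X$,
\begin{align*}
N_\Pth(X+Y)-N_\Pth(X)&=\frac{r_\PP}{24}\,Y+O\left(\frac{Y}{(\log X)^{1/4}}\right),\\
N_\Ppr(X+Y)-N_\Ppr(X)&=\frac{s_\PP}{8}\,\frac{Y}{\log X}+O\left(\frac{Y}{(\log X)^{5/4}}\right).
\end{align*}
\end{theorem}

We do not settle Conjecture~\ref{conj}. Section~\ref{sec:open} gives a heuristic reason to doubt it.

\subsection{Earlier work}
Sarnak \cite{Sar} observed that the curvatures adjacent to a fixed circle are the primitive values of a shifted binary quadratic form. Bourgain and Fuchs \cite{BF} bounded the overlaps between many such forms and obtained $N_\PP(X)\gg X$. Bourgain \cite{Bou} showed that a positive proportion of the primes occur in $\PP$. Bourgain and Kontorovich \cite{BK} showed that $\PP$ misses only $O(X^{1-\delta})$ admissible integers up to $X$, for some $\delta>0$. By \cite{HKRS}, it can miss infinitely many.

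A prime component is not a group orbit, so the expansion properties used in \cite{Bou,BK} are not available. The bound \eqref{eq:old} combines the method of \cite{BF} with a count of primes represented by a fixed shifted form \cite{FHRSS}. It uses two layers of circles around one circle of the component.

\subsection{Multiplicities and sifted sets}
Let $m(n)$ be the number of circles of curvature $n$ in $\Pth$. If $n$ is an odd prime, all of them lie in $\Ppr$. Given $\eta>0$ and a set $\HH=\{h_1,\dots,h_k\}$ of $k\ge0$ integers, put
\[
\Sift=\{n\in(X,X+Y] : \text{no } n+h_i \text{ has a prime factor below } X^\eta\}.
\]

\begin{theorem}\label{thm:sifted}
Fix $\Ppr$, $\eps$, $\eta$ and $\HH$. For $X^{2/3+\eps}\le Y\le X$,
\[
\#\{n\in\Sift : n \text{ is admissible and } m(n)<(\log X)^{1/4}\}\ll \frac{Y}{(\log X)^{k+1/4}}.
\]
\end{theorem}

Theorem~\ref{thm:main} follows from the cases $\HH=\emptyset$ and $\HH=\{0\}$, together with the prime number theorem for progressions modulo $24$ in short intervals (see \cite{PPS}).

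\subsection{Size and gaps}
It is conjectured in \cite[\S1.3]{FFH} that $C_\Ppr(X)/\pi(X)$ and $C_\Pth(X)/X$ tend to infinity. The same two cases of Theorem~\ref{thm:sifted} prove this with a rate.

\begin{corollary}\label{cor:growth}
We have $C_\Ppr(X)\gg\pi(X)(\log X)^{1/4}$ and $C_\Pth(X)\gg X(\log X)^{1/4}$.
\end{corollary}

Question 5 of \cite[\S9]{FFH} asks about gaps between the primes of a component, and suggests Maynard's sieve.

\begin{corollary}\label{cor:gaps}
Let $p_1<p_2<\cdots$ be the distinct curvatures of a prime component. Then $p_{j+1}-p_j\ll p_j^{2/3+\eps}$ for every $\eps>0$, and $\liminf_j\,(p_{j+t}-p_j)<\infty$ for every $t\ge1$.
\end{corollary}

\subsection{Outline: curvatures in many layers}
Define the \emph{mass} $\lambda$ of a family of circles to be the sum of their radii. Let $R(n)$ count the neighbours of curvature $n$ of a family in $\Ppr$. We show that $R(n)$ has variance $O(\lambda\log\log X)$ about a local model of average size $\asymp\lambda$. This sharpens the overlap estimate of \cite{BF}. It rests on Selberg's treatment of the hyperbolic circle problem, which is the source of the exponent $2/3$.

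We prove the variance bound with a sieve weight inserted, so it also holds on the primes. This use of a majorant is familiar from work of Green and Tao \cite{GT}. Since the neighbours of prime curvature belong to the component, the variance bound can be fed back into itself: a family of large mass produces a new family of prime circles. Iterating through unboundedly many layers makes the mass grow faster than $(\log X)^{1/4}$. A theorem on primes represented by a shifted form is needed only to start the iteration, and only for fixed forms.

\subsection{Paper structure and notation}
Sections~\ref{sec:background} and \ref{sec:local} contain background and the local model. Sections~\ref{sec:pairs} and \ref{sec:variance} prove the variance bound. Section~\ref{sec:growth} carries out the iteration, and Section~\ref{sec:proof} proves Theorem~\ref{thm:sifted} and Corollary~\ref{cor:gaps}.

The letters $\ell,p,q$ denote primes, $\chi$ is the nontrivial character modulo $4$, and $\omega(n)$ is the number of prime divisors of $n$. We write $Nz=|z|^2$, and call $z\in\ZZ[i]$ \emph{primitive} if no rational prime divides it. For large $X$ put
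\[
L=\log X,\qquad w=w_X=\exp((\log L)^2),\qquad D=\exp((\log L)^4).
\]
A quantity is \emph{negligible} if it is $O_A(L^{-A})$ for every $A$. Implied constants may depend on $\Ppr,\eps,\eta,\HH$, unless they are called absolute.

\section{Background}\label{sec:background}

\subsection{Admissible classes}\label{sec:classes}
By \cite[Proposition 2.1]{HKRS}, admissibility consists of two independent conditions. Modulo $8$, the allowed set is one of
\[
\{0,4,1\},\qquad\{0,4,5\},\qquad\{2,6,3,7\}.
\]
Modulo $3$, it is $\{0,1\}$ or $\{0,2\}$. Let $\mathcal O$ be the set of allowed odd classes modulo $8$. It is preserved by $a\mapsto2-a$. We also recall that every Descartes quadruple in $\PP$ has exactly two odd entries.

\subsection{Quadratic families and Gaussian lattices}
Let $C$ be the first circle of a Descartes quadruple with curvatures $(a,b,c,d)$, where $a>0$. The form
\[
f_C(x,y)=(a+b)x^2+(a+b+c-d)xy+(a+c)y^2
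\]
is primitive and positive definite of discriminant $-4a^2$. The circles tangent to $C$ correspond to the coprime pairs $\pm(x,y)$, and have curvatures $f_C(x,y)-a$. As the quadruple containing $C$ varies, $f_C$ runs through a $\operatorname{GL}_2(\ZZ)$-class. See \cite{GLMWY}, \cite{Sar} and \cite[\S3]{HKRS}.

For an odd prime $p$, the group $G_p=(\ZZ[i]/p)^\times/(\ZZ/p)^\times$ is cyclic of order $p-\chi(p)$. We write $[z]$ for the class of $z$, so that $[\bar z]=[z]^{-1}$.

\begin{lemma}\label{lem:lattice}
\leavevmode
\begin{enumerate}
\item If $C\in\Ppr$ has curvature $p$, then $f_C$ is equivalent to the norm form on a lattice $\Lambda_C=\ZZ\xi_C+p\ZZ[i]$ with $p\nmid N\xi_C$.
\item A given lattice equals $\Lambda_C$ for $O(1)$ circles $C\in\Ppr$.
\item A circle of curvature $n>0$ touches at most three circles of smaller curvature. If $n$ is odd, at most one of these has odd curvature.
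\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $f_C=Ax^2+2Bxy+Ey^2$, with $AE-B^2=p^2$. After a change of variables, $p\nmid A$ and $p\mid B$. Then $p^2\mid E$, so $f_C(x,y)=g(x,py)$ for an integral form $g$ of discriminant $-4$. This $g$ is equivalent to the norm form on $\ZZ[i]$.

(2) If $\Lambda_C=\Lambda_{C'}$, then $C$ and $C'$ are the first circles of quadruples with equal curvatures. Hence a Euclidean symmetry of $\PP$ takes $C$ to $C'$. A bounded packing has finitely many symmetries. The only unbounded packing is the strip $(0,0,1,1)$ \cite{GLMWY}. There $\Ppr$ is confined between two consecutive unit circles, so only finitely many symmetries are relevant.

(3) The form $f$ of the circle satisfies $f(\mathbf x)f(\mathbf y)\ge n^2\det(\mathbf x,\mathbf y)^2$. Two distinct neighbours of smaller curvature have $f(\mathbf x),f(\mathbf y)<2n$. Thus $\det(\mathbf x,\mathbf y)=\pm1$, and $\mathbf x\not\equiv\mathbf y\pmod 2$. On the three nonzero classes modulo $2$, the function $f-n$ has the parities of the other three entries of a quadruple. Both claims follow.
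\end{proof}

Fix a choice of $\xi_C$ for each $C\in\Ppr$. Let $p_C$ be the curvature of $C$, and put
\[
\Lambda_C^*=\Lambda_C\setminus p_C\ZZ[i]=\{z:[z]=[\xi_C]\},\qquad
r_C(n)=\tfrac12\#\{z\in\Lambda_C^*\text{ primitive}: Nz=n+p_C\}.
\]
Then $C$ touches at least $r_C(n)$ circles of curvature $n$. If $\FF\subset\Ppr$ has all its curvatures below $n$, Lemma~\ref{lem:lattice}(3) gives
\begin{equation}\label{eq:mult}
\sum_{C\in\FF}r_C(n)\le3m(n),\qquad\text{and}\qquad \sum_{C\in\FF}r_C(n)\le m(n)\quad\text{if $n$ is odd}.
\end{equation}

\subsection{Analytic tools}
Besides the Bombieri--Vinogradov theorem and the spectral theory in Section~\ref{sec:pairs}, we use four results.

\smallskip\noindent
\textbf{(T1)} If $\UU\subset\ZZ[i]$ is a union of classes modulo $Q$ and has density $\mathfrak u$, then
\[
\#\{z\in\UU:Nz\le t\}=\pi\mathfrak u t+O(Q^2(1+t)^{1/3}).
\]
This follows by applying to each class the classical exponent $1/3$ in the circle problem, which is uniform in the centre of the circle.

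\smallskip\noindent
\textbf{(T2)} (Upper bound sieve, \cite[Chapter 6]{IK}.) Given $k$ and $y\ge2$, there are weights $\alpha_d$ on the squarefree $d<y$ with $\alpha_1=1$, $|\alpha_d|\le1$ and $\sum_{d\mid n}\alpha_d\ge0$ for all $n$, such that
\[
\sum_d\alpha_dg(d)\ll_k\prod_{\ell<y}(1-g(\ell))
\]
for every multiplicative $g$ with $0\le g(\ell)\le\min(1/2,2k/\ell)$.

\smallskip\noindent
\textbf{(T3)} (Pollack, \cite[Theorem 1.1]{Pol}.) Let $g\ge0$ be multiplicative and bounded by the divisor function. For each $\ell$ in a set $\mathcal L$ of primes up to $y$, delete one nonzero class modulo $\ell$. The sum of $g(n)$ over the remaining $n\le y$ is
\[
\ll\frac{y}{\log y}\exp\Big(\sum_{\ell\le y}\frac{g(\ell)}{\ell}-\sum_{\ell\in\mathcal L}\frac1\ell\Big),
\]
with an absolute implied constant.

\smallskip\noindent
\textbf{(T4)} (Assing--Blomer--Li, a special case of \cite[Theorem 2.1]{ABL}.) Fix $A>0$, integers $a\ne0$ and $Q\ge1$, and invertible classes $c_0,c_1$ modulo $Q$. Uniformly for $Z\le y^{1/2}$,
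\[
\sum_{\substack{d\le Z,\ (d,a)=1\\ d\equiv c_0\ (Q)}}\Big(\sum_{\substack{q\le y,\ q\equiv a\ (d)\\ q\equiv c_1\ (Q)}}\log q-\frac{y}{\varphi(dQ)}\Big)\ll\frac{y}{(\log y)^A}.
\]

\section{Local properties of a quadratic family}\label{sec:local}

\subsection{The model}
Let $z$ be uniformly distributed in $\ZZ_\ell[i]\setminus\ell\ZZ_\ell[i]$. Counting modulo $\ell$ (or modulo $8$) and applying Hensel's lemma, one finds that $Nz$ has the following density on $\ZZ_\ell$:
\[
\sigma_\ell(n)=\frac{1+\chi(\ell)\mathbf 1_{\ell\mid n}}{1+\chi(\ell)/\ell}\quad(\ell>2),\qquad
\sigma_2(n)=\frac83\left(\mathbf 1_{n\equiv1\,(4)}+\mathbf 1_{n\equiv2\,(8)}\right).
\]
Let $\Pi=\prod_{2<\ell\le w}\ell$, and define
\begin{equation}\label{eq:model}
b_X(n)=\frac3\pi\,\sigma_2(n)\prod_{\ell\mid\Pi}\Big(1+\frac{\chi(\ell)}\ell\Big)^{-1}\sum_{\substack{a\mid(n,\Pi)\\ a\le D}}\chi(a).
\end{equation}
The product is $\asymp1$, so $b_X\ll D$. Without the restriction $a\le D$, the right side would equal $\frac3\pi\prod_{\ell\le w}\sigma_\ell(n)$. Our model for $r_C(n)$ is $b_X(n+p_C)/p_C$.

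\subsection{The model at primes}
Let $\EE_x$ denote the average over the primes $x<q\le2x$, with weights proportional to $1/q$. Put
\[
\kappa=\frac2\pi\prod_{\ell>2}\Big(1+\frac{\chi(\ell)}{(\ell-1)(\ell+\chi(\ell))}\Big).
\]
Since $\sum_{j\ge4}(4j+2)^{-2}<1/64$, we have
\[
\kappa>\frac2\pi\cdot\frac34\cdot\frac{25}{24}\cdot\frac{35}{36}\cdot\frac{99}{100}\cdot\frac{63}{64}>0.47>\frac{12^{1/4}}4.
\]
For the rest of the paper we can therefore fix $c$ with
\begin{equation}\label{eq:c}
\tfrac14<c<\tfrac12,\qquad c\,12^c<\kappa.
\end{equation}

\begin{lemma}\label{lem:model}
Let $K$ be fixed and $x\le X\le x^K$. The following estimates are uniform in $p$ and $n$.
\begin{enumerate}
\item For a prime $p>w_x$, we have $\EE_x\,b_x(q+p)=\kappa+o(1)$. Only $q\equiv2-p\pmod 8$ contribute.
\item Let $p>3$ be a prime curvature of $\PP$. Let $n$ be admissible, and either even or congruent to $p$ modulo $8$. Then $\EE_x\,b_x(q+p)b_X(q+n)\ge(\log L)^{-O(1)}$.
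\item For all integers $p$ and $n$, both $\EE_x\,b_x(q+p)^2$ and $\EE_x\,|b_x(q+p)|\,b_X(q+n)^2$ are at most $(\log L)^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand each factor by \eqref{eq:model}. Each term restricts $q$ to classes modulo an integer at most $8D^3$, so the Bombieri--Vinogradov theorem evaluates the average with negligible error. In the main term, removing a restriction $a\le D$ costs at most
\[
D^{-1/\log w}\prod_{\ell\le w}(1+O(1/\ell))\ll w^{-1}(\log L)^{O(1)}
\]
by Rankin's trick, and similarly for the parameters attached to $x$. This is negligible. What remains is $3/\pi$ for each factor, times an Euler product. Its factor at $\ell$ is the average, over $q\in\ZZ_\ell^\times$, of the product of those $\sigma_\ell$ that are present.

In (1), the Euler factor is $2/3$ at $2$. At odd $\ell\le w_x$ it is $(1+\frac{\chi(\ell)}{\ell-1})/(1+\frac{\chi(\ell)}{\ell})$. This gives $\kappa$.

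In (2), the factors at $\ell\ge5$ are $1+O(1/\ell)$. They are also $\gg1$, because some unit avoids both $-p$ and $-n$. By Section~\ref{sec:classes}, the class $q\equiv p$ contributes positively at $3$, and the class $q\equiv2-p\pmod 8$ contributes positively at $2$. So the product is at least $(\log w)^{-O(1)}$.

For (3), replace $\chi(a)$ by $1$ in \eqref{eq:model}. All the Euler factors are then $1+O(1/\ell)$.
\end{proof}

\section{Counting common values of two forms}\label{sec:pairs}

Let $\UU\subset\ZZ[i]^2$ be defined by congruence conditions modulo $Q$, imposed prime by prime, and let $h\ge1$. Restrict the Haar probability measure of $\ZZ_\ell[i]^2$ to the closure of $\UU$, and push it forward by $Nz-Nz'$. Let $\dens_\ell$ be the density of the resulting measure at $h$, and put $\dens=\prod_\ell\dens_\ell$.

\begin{proposition}\label{prop:pairs}
Let $4\mid Q$, $h\le\min(Q,X^{1/2})$ and $1\le Y\le X$. Let $\phi$ be smooth and supported on an interval of length $2Y$ in $[X/2,3X]$, with $\phi^{(j)}\ll_jY^{-j}$. Then
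\[
\sum_{\substack{(z,z')\in\UU\\ Nz-Nz'=h}}\phi(Nz)=\pi^2\dens\int\phi+O\Big(X^{o(1)}Q^{3/2}\dens^{1/2}\Big(\frac{h^{1/2}X}{Y^{1/2}}+Y\Big(\frac hX\Big)^{25/64}\Big)\Big).
\]
\end{proposition}

The proof is Selberg's method, as in \cite[Chapter 12]{Iwa}. We control the dependence on $Q$ by a simple case of the large sieve on hyperbolic surfaces (compare \cite{Cha}).

\begin{proof}
For $z=x+iy$ and $z'=x'+iy'$, let
\[
g=\begin{pmatrix}x+x'&y+y'\\ y'-y&x-x'\end{pmatrix}.
\]
This identifies $\ZZ[i]^2$ with a sublattice of index $4$ in $M_2(\ZZ)$, and $\det g=Nz-Nz'$. Let $\varrho$ denote hyperbolic distance. If $\det g=h$, then $h\cosh\varrho(i,gi)=Nz+Nz'$. Hence $\phi(Nz)=\Phi(\varrho(i,gi))$, where $\Phi(\varrho)=\phi(h(1+\cosh\varrho)/2)$.

Let $\beta$ run over representatives of the left $\SL_2(\ZZ)$-orbits on integer matrices of determinant $h$. There are $O(hL)$ of them. Put $\Gamma=\Gamma(2Q)$ and $G=\SL_2(\ZZ)/\Gamma$. Let $G_\beta$ be the set of $s\in G$ for which $s\beta$ comes from $\UU$. Our sum equals
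\begin{equation}\label{eq:unfold}
\sum_\beta\sum_{s\in G_\beta}\sum_{\gamma\in\Gamma}\Phi(\varrho(s^{-1}i,\gamma\beta i))
=\sum_\beta\sum_j\widehat\Phi(t_j)\Big(\sum_{s\in G_\beta}u_j(s^{-1}i)\Big)\overline{u_j(\beta i)}.
\end{equation}
Here $\sum_j$ denotes the full spectral expansion on $\Gamma\backslash\mathbb H$, including the Eisenstein integrals, with eigenvalues $\frac14+t_j^2$, and
\[
\widehat\Phi(t)=2\pi\int_0^\infty\Phi(\varrho)P_{-1/2+it}(\cosh\varrho)\sinh\varrho\,d\varrho.
\]

\emph{The main term.} The surface has area $\pi|G|/6$, and $\Phi$ has integral $\frac{4\pi}h\int\phi$ over $\mathbb H$. So the constant eigenfunction contributes $\frac{24}h\sum_\beta\frac{|G_\beta|}{|G|}\int\phi$.

The $\beta$ also represent the $\SL_2(\widehat\ZZ)$-orbits of determinant $h$ in $M_2(\widehat\ZZ)$. Right multiplication by $\beta$ scales Haar measure on $M_2(\mathbb Q_\ell)$ by $|h|_\ell^2$, and multiplies determinants by $h$. Thus $\SL_2(\ZZ_\ell)\beta$ contributes $(1-\ell^{-2})|h|_\ell$ to the density of $\det$ at $h$. The product of these numbers is $6/(\pi^2h)$. Allowing for the index $4$, we obtain
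\begin{equation}\label{eq:mass}
\pi^2\dens=\frac{24}h\sum_\beta\frac{|G_\beta|}{|G|}.
\end{equation}
This identifies the main term.

\emph{The transform.} Put $T=X/h$ and $\Delta=Y/X$. The function $\Phi$ is supported on an interval of length $O(\Delta)$ on which $e^\varrho\asymp T$, and $\Phi^{(j)}\ll_j\Delta^{-j}$. By Kim--Sarnak \cite{KS}, the nonconstant spectrum has $|\operatorname{Im}t_j|\le7/64$. From $P_{-1/2+it}(\cosh\varrho)\ll(1+\varrho)e^{(|\operatorname{Im}t|-1/2)\varrho}$ we get
\begin{equation}\label{eq:smallt}
\widehat\Phi(t_j)\ll\Delta T^{39/64}L.
\end{equation}
For real $t$ with $|t|\ge1$ we use
\[
P_{-1/2+it}(\cosh\varrho)=\sum_\pm\frac{\Gamma(\pm it)}{\sqrt\pi\,\Gamma(\frac12\pm it)}e^{(-1/2\pm it)\varrho}\,{}_2F_1(\tfrac12,\tfrac12\mp it;1\mp it;e^{-2\varrho}).
\]
The coefficients of the hypergeometric series have modulus at most $1$. Estimating trivially, or integrating by parts twice, gives
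\begin{equation}\label{eq:larget}
\widehat\Phi(t)\ll\Delta T^{1/2}|t|^{-1/2}(1+\Delta|t|)^{-2}.
\end{equation}

\emph{The spectral sum.} For $U\ge1$ we claim that
\begin{equation}\label{eq:bessel}
\sum_{|t_j|\le U}\Big|\sum_{s\in G_\beta}u_j(s^{-1}i)\Big|^2\ll U^2|G_\beta|,\qquad
\sum_{|t_j|\le U}|u_j(\beta i)|^2\ll U^2,
\end{equation}
with absolute constants. The indicator of a disc of radius $1/(10U)$, divided by its area, has transform $\gg1$ for $|t_j|\le U$ and squared norm $O(U^2)$. Centre one such function at each $s^{-1}i$, periodize under $\Gamma$, and apply Bessel's inequality to their sum. The discs overlap boundedly, since $O(1)$ elements of $\SL_2(\ZZ)$ move $i$ by at most $1$. This proves the first bound. The second follows in the same way. Indeed $\beta^{-1}\Gamma\beta\subset I+\frac{2Q}hM_2(\ZZ)$ and $h\le Q$, so $O(1)$ elements of $\Gamma$ move $\beta i$ by at most $1$.

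Now apply Cauchy--Schwarz in dyadic ranges of $t_j$, with \eqref{eq:smallt} for $|t_j|\le1$ and \eqref{eq:larget} otherwise. The nonconstant spectrum contributes to \eqref{eq:unfold}
\[
\ll(\Delta T^{39/64}L+T^{1/2}\Delta^{-1/2})\sum_\beta|G_\beta|^{1/2}.
\]
Finally, Cauchy--Schwarz, \eqref{eq:mass} and $|G|\ll Q^3$ give $\sum_\beta|G_\beta|^{1/2}\ll hL^{1/2}Q^{3/2}\dens^{1/2}$.
\end{proof}

\section{A variance bound for the neighbours of a family}\label{sec:variance}

Put $P=X^{\eps/4}$, so that $P\le X^{1/12}$. An \emph{$(X,\eps)$-family} is a set $\FF\subset\Ppr$ whose curvatures lie in $[e^{\sqrt L},P]$, with at most $L^3$ circles of each curvature. We attach to it
\[
\lambda=\sum_{C\in\FF}\frac1{p_C},\qquad R(n)=\sum_{C\in\FF}r_C(n),\qquad B(n)=\sum_{C\in\FF}\frac{b_X(n+p_C)}{p_C}.
\]
Note that $\lambda\ll L^4$.

Let $\delta=\min(\eta,\eps/100)$. We define sets of classes modulo $\ell$ by
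\[
\Omega_\ell=\HH\cap\{0\}\quad(2<\ell\le w),\qquad\Omega_\ell=-\HH\quad(w<\ell<X^\delta),
\]
and $\Omega_\ell=\emptyset$ for the other primes. Put $V=\prod_\ell(1-|\Omega_\ell|/\ell)$. Then $V=L^{-k+o(1)}$, and $V\asymp1/L$ when $\HH=\{0\}$.

\begin{proposition}\label{prop:variance}
Let $X^{2/3+\eps}\le Y\le X$, and let $\FF$ be an $(X,\eps)$-family with $\lambda\ge1$. Then $R=B+E_1+E_2$, where
\[
\sum_{n\in\Sift}E_1(n)^2\ll\lambda YV\log L,\qquad\sum_{X<n\le X+Y}|E_2(n)|\ll_AYL^{-A}
\]
for every $A$. The constants do not depend on $\FF$.
\end{proposition}

\subsection{Truncation and sieve weights}
Let $\theta(z)=\sum_{e\le w,\ e\mid z}\mu(e)$, where $e$ runs over positive integers, and put
\[
\tilde r_C(n)=\frac12\sum_{\substack{z\in\Lambda_C^*\\ Nz=n+p_C}}\theta(z),\qquad
E_C(n)=\tilde r_C(n)-\frac{b_X(n+p_C)}{p_C}.
\]
We take $E_1=\sum_CE_C$ and $E_2=\sum_C(r_C-\tilde r_C)$. If $z\in\Lambda_C^*$ and $e\mid z$, then $z/e\in\Lambda_C^*$. So (T1) gives
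\[
\sum_{X<n\le X+Y}|E_2(n)|\ll\sum_{C\in\FF}\ \sum_{w<e\le2\sqrt X}\Big(\frac Y{p_Ce^2}+\frac{P^2X^{1/3}}{e^{2/3}}\Big)\ll\frac{\lambda Y}w+L^3P^3X^{1/2}.
\]
This proves the bound for $E_2$.

Take the weights of (T2) with $y=X^\delta$. Let $\nu(n)$ be the sum of $\alpha_d$ over those $d$ such that $n\bmod\ell\in\Omega_\ell$ for all $\ell\mid d$. Then $\nu\ge0$, and $\nu=1$ on $\Sift$. Let $\phi(t)=\phi_0((t-X)/Y)$, where $\phi_0\ge0$ is a fixed smooth function supported in $[-\frac12,\frac32]$ and equal to $1$ on $[0,1]$. It suffices to prove
\begin{equation}\label{eq:goal}
\sum_{C,C'\in\FF}\sum_n\phi(n)\nu(n)E_C(n)E_{C'}(n)\ll\lambda YV\log L.
\end{equation}

\subsection{Pairs with distinct curvatures}

\begin{lemma}\label{lem:off}
The pairs with $p_C\ne p_{C'}$ contribute $O_A(YL^{-A})$ to \eqref{eq:goal}.
\end{lemma}

\begin{proof}
Let $p=p_C>p'=p_{C'}$. Define functions on $\ZZ_\ell$ by
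\[
s_\ell(n)=\sigma_\ell(n+p)\quad(\ell\ne p),\qquad
s_p(n)=\frac{\mathbf 1_{p\nmid n}}{1-p^{-2}}\Big(1+\leg{nN\xi_C}{p}\Big).
\]
Put $s_\ell^\flat=s_\ell$ for $\ell\le w$, and $s_\ell^\flat=1$ for $\ell>w$. Primed symbols will refer to $C'$.

Multiplying out $E_CE_{C'}$ gives four sums. In each we expand $\nu$, every $\theta$ and every $b_X$. Call the divisor variables $d$, then $e,e'$, then $a,a'$; only some of them occur in a given sum. What remains is a smooth count, under congruence conditions, of one of three kinds of object:
\begin{itemize}
\item pairs $(z,z')$ with $Nz-Nz'=p-p'$, which we count by Proposition~\ref{prop:pairs};
\item single Gaussian integers, which we count by (T1) and partial summation;
\item integers $n$, which we count with error $O(1)$ per residue class.
\end{itemize}
The main term is $\pi^2$, $\pi$ or $1$ respectively, times $\int\phi$, times a product of local densities.

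\emph{Local densities.} The density at $\ell$ is the integral of $\upsilon_\ell(n)\upsilon_\ell'(n)$ over the $n\in\ZZ_\ell$ that satisfy the conditions coming from $\nu$ and $b_X$. Here $\upsilon_\ell=1$ if there is no variable $z$. Otherwise $\upsilon_\ell$ is the density of $Nz-p$. For $\ell\ne p$ this is
\[
\upsilon_\ell(n)=(1-\ell^{-2})\sum_{\substack{j\ge0\\ \ell^{2j}\mid n+p}}\sigma_\ell\Big(\frac{n+p}{\ell^{2j}}\Big),
\]
with the term $j=0$ omitted if $\ell\mid e$. At $p$ it is $p^{-1}(1-p^{-2})s_p(n)$, or $0$ if $p\mid e$.

It follows that for $\ell\nmid pp'$ the local density is
\begin{equation}\label{eq:localbounds}
\begin{cases}
O(\ell^{-2})&\text{if }\ell\mid ee',\\
O(\ell^{-1})&\text{if }\ell\mid daa',\\
1+O(\ell^{-2}+\ell^{-1}\mathbf 1_{\ell\mid p-p'})&\text{otherwise.}
\end{cases}
\end{equation}
At $\ell=p$ and $\ell=p'$, the same upper bounds hold with an extra factor $O(1/\ell)$. In particular, the product of the densities is at most $X^{o(1)}/(pp')$.

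\emph{Error terms.} In Proposition~\ref{prop:pairs} we take $Q=4pp'ee'd$, so that $Q^{3/2}\dens^{1/2}\le P^2X^{3\delta/2+o(1)}$. Summing over $d,e,e',C,C'$ gives a total error
\[
\ll X^{3\delta}P^4\Big(\frac{P^{1/2}X}{Y^{1/2}}+Y\Big(\frac PX\Big)^{25/64}\Big)\le YX^{3\delta}\big(X^{-3\eps/8}+X^{-19/768}\big).
\]
The other three sums have total error $O(P^3X^{1/3+4\delta})$. Since $\delta\le\eps/100\le1/300$, all these errors are smaller than $Y$ by a power of $X$.

\emph{Main terms.} We remove the restrictions $e,e'\le w$ and $a,a'\le D$. To bound the added terms, multiply their absolute values by $([e,e']/w)^{1/2}$ or by $([a,a']/D)^{1/\log w}$, and sum over all the variables. By \eqref{eq:localbounds}, the result is
\[
\ll\frac Y{pp'w}\prod_{\ell\le X}(1+O(\ell^{-1}))\prod_\ell(1+O(\ell^{-3/2}))\ll\frac{YL^{O(1)}}{pp'w}.
\]
The complete sums over $e,e',a,a'$ factor over the primes. Since $\frac\pi2\prod_\ell(1-\ell^{-2})=\frac3\pi$, the main term from $\tilde r_C\tilde r_{C'}$ becomes
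\begin{equation}\label{eq:singular}
\frac{9\int\phi}{\pi^2pp'}\sum_d\alpha_d\prod_{\ell\mid d}\int_{\Omega_\ell+\ell\ZZ_\ell}s_\ell s_\ell'\ \prod_{\ell\nmid d}\int_{\ZZ_\ell}s_\ell s_\ell'.
\end{equation}
The other three main terms are obtained by putting a $\flat$ on $s$, on $s'$, or on both.

The four expressions have the same factors at $\ell\le w$. For $\ell>w$, in all four cases, the two integrals are $|\Omega_\ell|/\ell+O(\ell^{-2})$ and $1+O(\ell^{-2})$. The only exceptions are the $O(L)$ primes dividing $pp'(p-p')\prod_i(p-h_i)(p'-h_i)$, where the errors are $O(1/\ell)$. These errors sum to $O(L/w)$. Replace the integrals by $|\Omega_\ell|/\ell$ and $1$, one prime at a time. Each replacement changes the sum over $d$ by at most $L^{O(1)}$ times the error at that prime. Thus the four main terms agree up to $O(YL^{O(1)}/(pp'w))$. They occur with signs $+,-,-,+$, and summing over $C,C'$ proves the lemma.
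\end{proof}

\subsection{Pairs with equal curvatures}

\begin{lemma}\label{lem:diag}
The pairs with $p_C=p_{C'}$ contribute $O(\lambda YV\log L)$ to \eqref{eq:goal}.
\end{lemma}

\begin{proof}
For each $p$,
\[
\Big(\sum_{p_C=p}E_C\Big)^2\ll\Big(\sum_{p_C=p}\tilde r_C\Big)^2+\frac{L^6D^2}{p^2}.
\]
Since $p\ge e^{\sqrt L}$ and $\sum_n\phi(n)\nu(n)\ll YL^{O(1)}$, the last term contributes a negligible multiple of $Y$ in total. Expanding the other square gives pairs $z\in\Lambda_C^*$, $z'\in\Lambda_{C'}^*$ of equal norm. By symmetry and $2|\theta(z)\theta(z')|\le\theta(z)^2+\theta(z')^2$, we may replace the weight of such a pair by
\[
\theta(z)^2\le\sum_{e\mid z}3^{\omega(e)},
\]
where now $e\le w^2$ and $e\mid2\Pi$.

By unique factorization, we can write $z=uv$ so that $z'$ or $\overline{z'}$ is an associate of $u\bar v$. Choose $Nv$ minimal. Interchanging $u$ and $v$ shows that $Nv\le2\sqrt X$. Moving rational factors into $u$ shows that $v$ is primitive. In $G_p$ we have
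\[
[\xi_{C'}]^{\pm1}\in[\xi_C][v]^{-2}\langle[i]\rangle.
\]
Let $\mathcal V_C$ be the set of $v$ that arise for a given $C$. As $G_p$ is cyclic and there are at most $L^3$ choices of $C'$, the set $\mathcal V_C$ lies in $O(L^3)$ lattices of index $p$. By Lemma~\ref{lem:lattice}(2), a triple $(C,u,v)$ arises from $O(1)$ pairs $(C',z')$. So it suffices to bound
\begin{equation}\label{eq:diag}
\sum_{C\in\FF}\sum_{v\in\mathcal V_C}\sum_e3^{\omega(e)}\sum_{\substack{u:\ uv\in\Lambda_C\\ e\mid uv}}(\phi\nu)(N(uv)-p),\qquad p=p_C.
\end{equation}

The variable $u$ runs over a lattice of index $pe^2/(e,Nv)$. By (T1), the inner sum is
\[
\frac{\pi\,(e,Nv)}{pe^2Nv}\Big(\int\phi\Big)\sum_d\alpha_dg(d)+O\big(P^2X^{4\delta}(X/Nv)^{1/3}\big).
\]
Here $g$ is multiplicative, and $g(\ell)$ is the proportion of the lattice on which $N(uv)-p$ lies in $\Omega_\ell$ modulo $\ell$. The errors contribute $O(P^3X^{2/3+5\delta})=O(YX^{-\eps/5})$ to \eqref{eq:diag}.

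If $\ell\nmid eNv$, then $g(\ell)\le\min(1/2,2k/\ell)$. Moreover $g(\ell)=|\Omega_\ell|/\ell+O(\ell^{-2})$ for such $\ell$, except at the $O(L)$ primes above $w$ that divide $p\prod_i(p-h_i)$. If $\ell\mid eNv$, then $N(uv)-p\equiv-p\pmod\ell$. In that case $g(\ell)\le1$, and $g(\ell)=0$ when $\ell\le w$.

Let $K$ be a large constant. If $Nv\le L^K$, then all prime factors of $eNv$ are at most $w$, and (T2) gives
\[
\sum_d\alpha_dg(d)\ll V\prod_{\ell\mid eNv}(1+1/\ell).
\]
After summing over $e$, these $v$ contribute to \eqref{eq:diag}
\[
\ll\lambda YV\sum_{0<Nv\le L^K}\frac1{Nv}\prod_{\ell\mid Nv}(1+O(1/\ell))\ll_K\lambda YV\log L.
\]

If $Nv>L^K$, we use $\sum_d|\alpha_d|g(d)\le2^{\omega(Nv)}L^{O(1)}$. A lattice of index $p$ contains $O(1+t/p)$ primitive $v$ with $Nv\le t$, because consecutive directions span disjoint triangles of area at least $p/2$. Also $\sum_{0<Nv\le X}4^{\omega(Nv)}/Nv\le L^{O(1)}$. By Cauchy--Schwarz, these $v$ contribute
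\[
\ll\lambda YL^{O(1)}\sum_{\substack{v\in\mathcal V_C\\ Nv>L^K}}\frac{2^{\omega(Nv)}}{Nv}\ll\lambda YL^{O(1)}\big(L^{-K}+Le^{-\sqrt L}\big)^{1/2},
\]
where $C$ is chosen to maximize the middle sum. The exponents $O(1)$ do not depend on $K$, so this is $O(\lambda YV)$ for large $K$.
\end{proof}

Lemmas~\ref{lem:off} and \ref{lem:diag} give \eqref{eq:goal}, and Proposition~\ref{prop:variance} follows.

\section{The growth of a prime component}\label{sec:growth}

\subsection{Prime neighbours of a fixed circle}
We need to count prime neighbours with multiplicity. The next lemma is a variant, for primitive representations, of classical results of Hooley \cite{Hoo} and Bredihin--Linnik \cite{BL}.

\begin{lemma}\label{lem:base}
There is an absolute $\kappa_0>0$ such that, for every $C\in\Ppr$ and all $x\ge x_0(C)$,
\[
\sum_{x<q\le2x}r_C(q)\ge\frac{\kappa_0}{p_C}\,\frac x{\log x}.
\]
Only $q\equiv2-p_C\pmod 8$ contribute.
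\end{lemma}

\begin{proof}
The last claim holds because the even norms of primitive elements are $2$ modulo $8$. Write $p=p_C$. For a character $\psi$ of $G_p/\langle[i]\rangle$, let $g_\psi(n)=\frac14\sum\psi(z)$, summed over the primitive $z$ of norm $n$ coprime to $p$. This function is multiplicative and bounded by the divisor function. By orthogonality,
\[
r_C(q)=\frac2{|G_p|}\sum_\psi\overline{\psi(\xi_C)}\,g_\psi(q+p).
\]

Suppose that $\psi^2\ne1$. We have $g_\psi(\ell)=0$ for $\ell\equiv3\pmod4$. For a split prime $\ell=N\varpi\ne p$,
\[
|g_\psi(\ell)|=2|\operatorname{Re}\psi(\varpi)|\le\tfrac32+\tfrac12\operatorname{Re}\psi^2(\varpi).
\]
The prime ideal theorem for the nontrivial ray class character $\psi^2$ gives $\sum_{\ell\le x}|g_\psi(\ell)|/\ell\le\frac34\log\log x+O_p(1)$. The integer $q+p$ avoids the nonzero class $p$ modulo each $\ell\le x$ other than $p$. So (T3) gives $\sum_q|g_\psi(q+p)|\ll_px(\log x)^{-5/4}$.

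The real characters are $1$ and $z\mapsto\leg{Nz}p$. Hence
\[
\sum_{x<q\le2x}r_C(q)=\frac2{|G_p|}\sum_{x<q\le2x}\Big(1+\leg{qN\xi_C}p\Big)g_1(q+p)+o\Big(\frac x{\log x}\Big).
\]
All terms of this sum are nonnegative. Let $y_0$ be a large absolute constant. We keep the $q$ for which $\leg{qN\xi_C}p=1$ and for which $n=(q+p)/2$ is $1$ modulo $4$ and has no prime factor up to $y_0$. Let $Q$ be the least common multiple of $8p$ and the primes up to $y_0$. The retained $q$ fill $\gg\varphi(Q)/\log y_0$ invertible classes modulo $Q$, with an absolute constant, and $(n,Q)=1$. With $\rho=1*\chi$,
\begin{equation}\label{eq:prim}
g_1(q+p)=g_1(n)\ge\rho(n)-\sum_{\ell>y_0,\ \ell^2\mid n}\rho(n/\ell^2).
\end{equation}

Unless $n$ is a square, $\rho(n)=2\sum_{d\mid n,\,d<\sqrt n}\chi(d)$. The squares contribute $O(x^{1/2+o(1)})$. Cut $(x,2x]$ into intervals of length about $x(\log x)^{-4}$, and on each replace the cutoff $\sqrt n$ by its value at the left endpoint. This affects $O(x(\log x)^{-4})$ pairs $(d,n)$. Now apply (T4) at the endpoints, with $a=-p$. For each retained class $c_1$ we obtain
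\[
\sum_{\substack{x<q\le2x\\ q\equiv c_1\ (Q)}}\rho(n)\log q\sim\frac{2x}{\varphi(Q)}\sum_{(d,Q)=1}\frac{\chi(d)}{\varphi(d)}
=\frac{2x}{\varphi(Q)}\prod_{\ell\nmid Q}\Big(1-\frac{\chi(\ell)}\ell\Big)^{-1}\Big(1+\frac{\chi(\ell)}{\ell(\ell-1)}\Big).
\]
The product has an absolute positive lower bound, since $\sum\chi(\ell)/\ell$ converges. So the first term of \eqref{eq:prim} sums to $\gg x/(\log y_0\log x)$.

For $y_0<\ell\le x^{1/4}$, write $q=2\ell^2n'-p$. The integer $n'$ avoids a nonzero class modulo each prime up to $x$ that does not divide $2\ell p$. By (T3), the sum of $\rho(n')$ is $O(x/(\ell^2\log x))$. The primes $\ell>x^{1/4}$ contribute $O(x^{3/4})$ trivially. So the subtracted terms in \eqref{eq:prim} sum to $O(x/(y_0\log x))$. These constants are absolute, and a large enough $y_0$ completes the proof.
\end{proof}

\subsection{From one layer to the next}

\begin{lemma}\label{lem:step}
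Let $\FF$ be an $(x,1/3)$-family with $1\le\lambda\le\log x$, and let $R$ and $B$ be the functions attached to it. For primes $x<q\le2x$ put
\[
m_\FF(q)=\big\lfloor\min\big(R(q),\,\max(B(q),0),\,(\log x)^3\big)\big\rfloor.
\]
Then $m_\FF(q)\le m(q)$, and
\[
\EE_x\,B(q)=(\kappa+o(1))\lambda,\qquad\EE_x\,|m_\FF(q)-B(q)|\ll(\lambda\log\log x)^{1/2}.
\]
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{eq:mult} and Lemma~\ref{lem:model}(1). Apply Proposition~\ref{prop:variance} with $X=Y=x$, $\HH=\{0\}$ and $\eta=1/2$. Here $V\asymp1/\log x$, so Cauchy--Schwarz gives $\EE_x|R-B|\ll(\lambda\log\log x)^{1/2}$. Since $R\ge0$, we have
\[
|m_\FF-B|\le|R-B|+B^2(\log x)^{-3}+1.
\]
Finally, $\EE_xB^2\le\lambda^2(\log\log x)^{O(1)}$ by Lemma~\ref{lem:model}(3).
\end{proof}

\subsection{Dyadic iteration}
Let $m^*(q)=\min(m(q),\lfloor(\log q)^3\rfloor)$, and put
\[
M_j=\min_{a\in\mathcal O}\sum_{\substack{2^j<q\le2^{j+1}\\ q\equiv a\ (8)}}\frac{m^*(q)}q,\qquad
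W_j=\sum_{2\sqrt j\le i\le j/12-1}M_i.
\]
For each $a\in\mathcal O$ there is then a $(2^j,1/3)$-family of mass at least $W_j$ whose curvatures are all congruent to $a$ modulo $8$.

\begin{proposition}\label{prop:growth}
With $c$ as in \eqref{eq:c}, we have $M_j\gg j^{c-1}$ and $W_j\gg j^c$ for all large $j$.
\end{proposition}

\begin{proof}
We first show that $jM_j\to\infty$. By Lemma~\ref{lem:base}, the prime neighbours of a circle of $\Ppr$ in the class $a$ have infinite mass, and they lie in the class $2-a$. Applying this twice shows that $\Ppr$ has infinite mass in each class of $\mathcal O$. Given $a\in\mathcal O$ and $K>0$, choose a finite set $\mathcal G\subset\Ppr$ in the class $2-a$ with mass at least $K$, and put $R=\sum_{C\in\mathcal G}r_C$. For large $x$ and $x<q\le2x$, \eqref{eq:mult} gives
\[
m^*(q)\ge R(q)-2R(q)^2(\log x)^{-3}.
\]
The mean square bound for sums of two squares gives $\sum_{n\le2x}R(n)^2\ll_{\mathcal G}x\log x$. By Lemma~\ref{lem:base}, the sum of $m^*(q)$ over the primes $q\equiv a\pmod8$ in $(x,2x]$ is therefore at least $(\kappa_0K-o(1))x/\log x$. As $K$ is arbitrary, $jM_j\to\infty$. It follows that $W_j/\log j\to\infty$.

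Now let $x=2^j$ and $a\in\mathcal O$. Choose an $(x,1/3)$-family $\FF$ in the class $2-a$ with
\[
\min(W_j,\sqrt j)\le\lambda\le\sqrt j+1.
\]
Then $\lambda/\log\log x\to\infty$, so Lemma~\ref{lem:step} gives $\EE_xm_\FF=(\kappa+o(1))\lambda$. The function $m_\FF$ is at most $m^*$ and is supported on the class $a$. Also $\sum_{x<q\le2x}1/q\sim1/j$. Fix $\kappa'$ with $c12^c<\kappa'<\kappa$. For all $j$ beyond some $j_0$ we obtain
\begin{equation}\label{eq:recursion}
M_j\ge\frac{\kappa'}j\min(W_j,\sqrt j)\qquad\text{and}\qquad\kappa'\sum_{2\sqrt j\le i\le j/12-1}i^{c-1}\ge j^c.
\end{equation}
The second inequality holds because the sum is asymptotic to $(j/12)^c/c$.

Enlarge $j_0$ so that $M_i>0$ for $i\ge2\sqrt{j_0}$. Choose $0<\gamma\le\kappa'$ with $M_i\ge\gamma i^{c-1}$ for $2\sqrt{j_0}\le i\le j_0$. By \eqref{eq:recursion} and induction, $M_j\ge\gamma j^{c-1}$ for all $j>j_0$. Summing gives the bound for $W_j$.
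\end{proof}

\section{Integers represented by thickened prime components}\label{sec:proof}

Large mass alone is not enough for Theorem~\ref{thm:sifted}. For instance, if every curvature of a family is $1$ modulo $7$, then no neighbour has curvature $-1$ modulo $7$. One further layer removes all such obstructions.

\subsection{A family without local obstructions}

\begin{proposition}\label{prop:family}
Let $a\in\mathcal O$. For large $X$ there is an $(X,\eps)$-family with $\lambda\asymp L^c$ such that
\[
B(n)\ge L^c(\log L)^{-O(1)}
\]
for every admissible $n$ that is even or congruent to $a$ modulo $8$.
\end{proposition}

\begin{proof}
Let $x$ run over the powers of $2$ in $[X^{\eps/8},\frac12X^{\eps/4}]$. By Proposition~\ref{prop:growth}, there is an $(x,1/3)$-family $\FF_x$ in the class $a$ with mass $\asymp L^c$. Let $B_x$ be its model, and write $m_x=m_{\FF_x}$. For each prime $q\in(x,2x]$ choose $m_x(q)$ circles of $\Ppr$ with curvature $q$, as Lemma~\ref{lem:step} permits. These circles, for all $x$ together, form an $(X,\eps)$-family.

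Put $H_x=\sum_{x<q\le2x}1/q$, so that $\sum_xH_x\asymp1$. Our family has
\[
\lambda=\sum_xH_x\,\EE_x\,m_x(q),\qquad B(n)=\sum_xH_x\,\EE_x\,m_x(q)b_X(q+n).
\]
Lemma~\ref{lem:step} gives $\lambda\asymp L^c$. By Lemma~\ref{lem:model}(2),
\[
\EE_x\,B_x(q)b_X(q+n)\ge L^c(\log L)^{-O(1)}.
\]
We have $|m_x-B_x|\le|B_x|$. By Cauchy--Schwarz, Lemma~\ref{lem:step} and Lemma~\ref{lem:model}(3), replacing $B_x$ by $m_x$ changes this average by at most
\[
\big(\EE_x|m_x-B_x|\big)^{1/2}\big(\EE_x|B_x(q)|\,b_X(q+n)^2\big)^{1/2}\le L^{3c/4}(\log L)^{O(1)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sifted}}
Since $|\mathcal O|\le2$, it suffices to fix $a\in\mathcal O$ and count the admissible $n\in\Sift$ that are even or congruent to $a$ modulo $8$. Take the family of Proposition~\ref{prop:family}. If $m(n)<L^{1/4}$, then $R(n)<3L^{1/4}\le B(n)/2$ by \eqref{eq:mult}, because $c>1/4$. So $|E_1(n)|$ or $|E_2(n)|$ is at least $B(n)/4\ge L^{c-o(1)}$. By Proposition~\ref{prop:variance}, the number of such $n$ is
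\[
\ll\frac{\lambda YV\log L}{L^{2c-o(1)}}+\frac Y{L^{k+1}}\ll\frac Y{L^{k+c-o(1)}}\ll\frac Y{L^{k+1/4}}.
\]
This proves the theorem, and with it Theorem~\ref{thm:main} and Corollary~\ref{cor:growth}.\qed

\subsection{Proof of Corollary~\ref{cor:gaps}}
The first claim follows from Theorem~\ref{thm:main}. For the second we use a result of Maynard \cite[Proposition 6.1 and the proof of Theorem 3.1, with $B=1$]{May}. Given $t$, let $k$ be large enough, and fix $k$ distinct linear forms with positive integer coefficients whose product has no fixed prime divisor. Then there is $\eta>0$ such that, for $\gg X/(\log X)^k$ integers $n\in[X,2X)$, at least $t+1$ of the forms are prime and none has a prime factor below $X^\eta$.

Let $a>0$ be admissible and coprime to $24$. Take the forms $24n+a+h_i$, where $h_i=24\,k!\,i$ for $1\le i\le k$. All their values are admissible. For each $i$, apply Theorem~\ref{thm:sifted} on $O(1)$ dyadic intervals, with $\HH=\{h_j-h_i:1\le j\le k\}$ and with $\eta/2$ in place of $\eta$. It shows that only $O(X/(\log X)^{k+1/4})$ of Maynard's integers $n$ give a value missing from $\Pth$. Each remaining $n$ gives $t+1$ curvatures of $\Ppr$ in an interval of length $h_k$.\qed

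\section{Open questions}\label{sec:open}

The reasoning in this section is heuristic.
\begin{enumerate}
\item Is $C_\Pth(X)=X(\log X)^{\kappa+o(1)}$? The recursion \eqref{eq:recursion} uses only tangencies between primes $p$ and $q$ with $p\le q^{1/12}$. Including all $p<q$ would suggest $M_j\approx\kappa j^{-1}\sum_{i<j}M_i$, and hence the exponent $\kappa\approx0.48$. This is close to the values $0.4649$ and $0.4715$ fitted to the data in \cite[\S8.2]{FFH}.
\item Is Conjecture~\ref{conj} false? If $m(n)$ behaves like a Poisson variable of mean $(\log n)^{\kappa+o(1)}$, then $n$ is missed with probability $\exp(-(\log n)^{\kappa+o(1)})$. Since $\kappa<1$, this predicts $X^{1-o(1)}$ exceptions up to $X$.
\item Can the saving in Theorem~\ref{thm:main} be made an arbitrary power of $\log X$? If the answer to (1) is yes, a second moment cannot save more than $(\log X)^{\kappa+o(1)}$. Going further seems to require correlations of three or more shifted forms.
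\end{enumerate}

\end{document}
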